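# Coordinates of $R[x,y]$ in every length: constructions, classification and degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a PID. We prove that every automorphism of $R[x,y]$, and hence every coordinate, is obtained from tame automorphisms by composition and by conjugation by $(px,y)$, with $p$ prime. An explicit invariant gives the exact number of nested conjugations required. We make no assumption on the length or on the characteristic. As applications, we determine for every $n$ the irreducible components of the variety of plane automorphisms of degree at most $n$, and we extend the theorems of Czerniakiewicz, Dixmier and Makar-Limanov from fields to Krull domains.

## 1 Introduction

1) Over a field, the Jung–van der Kulk theorem ([16], [17]) produces all automorphisms of the plane. Nagata [21] showed that it fails over a PID $R$ such as $K[z]$. Wright [24] wrote ${\rm GA}_2(R)$ as an amalgamated product, but one of its factors is not explicit. Over $\mathbb Q$-algebras there is a criterion for recognizing a given polynomial as a coordinate ([2]), but it does not produce coordinates.

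2) Constructions have therefore proceeded one length at a time. Length 1 is due to Russell and Sathaye ([22]). Length 2 was studied by Drensky and Yu [6] and by Edo and Vénéreau [10], and was completed by Edo [7]. Some families of length 3 appear in [8] and [9].

3) In Sections 3 and 4 we treat all lengths at once. The group ${\rm GA}_2(R)$ is the smallest group containing the tame automorphisms and stable under the operations
$$(F,G)\longmapsto\big(p^{-1}F(px,y),\,G(px,y)\big),\qquad p\text{ prime},\ F(0,y)\in pR[y].$$
More precisely, each automorphism has a *depth* in $R\smallsetminus\{0\}$. We give generators for the group of automorphisms whose depth divides a given element (Theorem 2). The depth measures exactly how many operations must be nested (Theorem 3).

4) Section 5 concerns the variety $\mathcal G_{\le n}$ of plane automorphisms of degree at most $n$, whose study goes back to [1]. Furter [13] found its irreducible components for $n\le 9$. To our knowledge, only finitely many $n$ have been treated since. We find the components for all $n$ and in any characteristic (Theorem 5). This follows from a description of the closure of every polydegree stratum in terms of degenerations to length one (Theorem 4), which contains the semicontinuity theorems of [14] and [15].

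5) In Section 6 we show that, over a Krull domain, plane automorphisms lift uniquely to the free associative algebra. Those of Jacobian 1 correspond bijectively to the automorphisms of the first Weyl algebra (Theorem 6).

6) The substitution $x\mapsto px$, and its name *transfer*, come from [10]. Related rescalings are used for stable tameness in [3]. Comparing nested polynomial rings over a discrete valuation ring, one division at a time, is an idea of Sathaye [23]. Our contribution is to run this comparison along the Bass–Serre tree (Proposition 1), which shows that transfers account for all wildness. We do not treat base rings of dimension two in Theorem 2, and we do not determine all degenerations to length one.

## 2 Preliminaries

**Notation.** Let $R$ be a domain with fraction field $K$.

a) We write $(f,g)$ for the endomorphism $x\mapsto f$, $y\mapsto g$, and $J(f,g)$ for its Jacobian determinant. Products are compositions of algebra homomorphisms.

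b) We write ${\rm GA}_2$, ${\rm Aff}_2$, ${\rm BA}_2$ and ${\rm TA}_2$ for the groups of all, affine, triangular and tame automorphisms. Triangular means of the form $(ax+P(y),by+c)$. A *coordinate* is a component of an automorphism.

c) If $R$ is a PID and $p$ is a prime, $R_p$ is the localization at $pR$ and $v_p$ is its valuation.

**Theorem 1 (Jung, van der Kulk).** *The group ${\rm GA}_2(K)$ is the amalgamated product of ${\rm Aff}_2(K)$ and ${\rm BA}_2(K)$ along their intersection.*

**Lemma 1** ([11], Lemma 1.1.8). *If $f,g\in R[x,y]$, $(f,g)\in{\rm GA}_2(K)$ and $J(f,g)\in R^*$, then $(f,g)\in{\rm GA}_2(R)$.*

**Definition 1.** A *frame* is a subspace $\langle f,g\rangle=K+Kf+Kg$ of $K[x,y]$ with $(f,g)\in{\rm GA}_2(K)$. An *axis* is a subspace $K+Kg$, where $g$ is a coordinate of $K[x,y]$. Two distinct frames are *adjacent* if they contain a common axis. A *walk* is a sequence of frames in which consecutive terms are equal or adjacent. We set $E=\langle x,y\rangle$.

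The stabilizers of $E$ and $K+Ky$ are ${\rm Aff}_2(K)$ and ${\rm BA}_2(K)$. By Theorem 1, frames and axes, joined by inclusion, form a tree. So two frames are joined by a unique shortest walk, called the *path* between them. Every walk with the same ends visits the frames of the path, in order.

If $\langle h,g\rangle$ and $\langle h',g\rangle$ are adjacent, then
$$h=\lambda h'+Q(g),\qquad \lambda\in K^*,\quad Q\in K[T],\quad \deg Q\ge2.\tag{1}$$
The degrees of the polynomials $Q$ along the path from $E$ to $\sigma E$ form the *polydegree* of $\sigma$. Their number is the *length* of $\sigma$, and their product is $\deg\sigma$ (see [12]).

From now on, $R$ is a PID unless stated otherwise.

**Definition 2.** A *model* is a subring $M=R[f,g]$ with $(f,g)\in{\rm GA}_2(K)$. For a frame $V$, the $R$-module $V\cap M$ has a basis $1,F,G$. We set $M_V=R[F,G]$. We denote by $j_M(V)\in R\smallsetminus\{0\}$ the Jacobian of $F,G$ with respect to $f,g$; it is defined up to a unit.

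The *height* of $V$ at $p$ is $v_p(j_M(V))$. We call $V$ *good* for $M$ if $j_M(V)$ is a unit, and *bad* otherwise. By Lemma 1, $V$ is good if and only if $M_V=M$. When no model is mentioned, we mean $A=R[x,y]$, and we write $j=j_A$.

**Remark.**

**1)** These notions commute with localization, and $j$ is invariant under ${\rm GA}_2(R)$.

**2)** Let $V=\langle F,G\rangle$ for arbitrary $F,G$, written as polynomials in the generators of $M$. The height of $V$ at $p$ is $v_p(J(F,G))$ minus the least valuation of a $2\times2$ minor of the matrix of non-constant coefficients of $F,G$. Indeed, this difference does not depend on $F,G$, and its second term vanishes for a basis of $V\cap M$. Hence, *on pairs of bounded degree, the height at $p$ is $p$-adically locally constant.*

**Definition 3.** The *depth* $\mathfrak d(\sigma)$ of $\sigma\in{\rm GA}_2(R)$ is the least common multiple of the $j(V)$, where $V$ runs through the path from $E$ to $\sigma E$. For $r\in R\smallsetminus\{0\}$, we set
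$$\Gamma(r)=\{\sigma\in{\rm GA}_2(R)\,;\ \mathfrak d(\sigma)\mid r\}.$$

Thus $\sigma\in\Gamma(r)$ if and only if some walk from $E$ to $\sigma E$ consists of frames with $j\mid r$. Translating, reversing and concatenating walks shows that $\Gamma(r)$ is a subgroup.

## 3 Constructions in every length

**Definition 4.** Let $p$ be a prime. An automorphism $\psi=(F,G)\in{\rm GA}_2(R)$ is *$p$-admissible* if $F(0,y)\in pR[y]$. Its *transfer* is then
$$T_p(\psi)=\big(p^{-1}F(px,y),\,G(px,y)\big)=\delta\psi\delta^{-1},\qquad\delta=(px,y).$$

By Lemma 1, $T_p(\psi)\in{\rm GA}_2(R)$. Since $\delta\psi^{-1}\delta^{-1}$ then has coefficients in $R$, the inverse $\psi^{-1}$ is also $p$-admissible.

**Theorem 2.** *Let $R$ be a PID.*

*1) We have $\Gamma(1)={\rm TA}_2(R)$.*

*2) Let $r=p^nr'$ with $p$ prime, $n\ge1$ and $p\nmid r'$. Then $\Gamma(r)$ is generated by $\Gamma(r')$ and the transfers $T_p(\psi)$ of the $p$-admissible elements $\psi\in\Gamma(r/p)$.*

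*Consequently, ${\rm GA}_2(R)$ is the only subgroup of ${\rm GA}_2(R)$ that contains ${\rm TA}_2(R)$ and is stable under transfers.*

The proof uses two local results and an approximation lemma. In Lemma 2 and Proposition 1, the base ring is a discrete valuation ring $O$, with uniformizer $p$ and residue field $\kappa$, and $A$ is any $O$-model. A bar denotes reduction in $A/pA$.

**Lemma 2.** *Let $V,V'$ be adjacent frames of heights $m\ge m'$. Let $1,g$ be a basis of $V\cap V'\cap A$, and complete it to a basis $1,g,h'$ of $V'\cap A$. Then $\bar g$ is transcendental over $\kappa$, and*
$$A_{V'}=O[g,h'],\qquad A_V=O[g,p^{m-m'}h'].$$

**Proof.** If $g\equiv c$ modulo $pA$ with $c\in O$, then $(g-c)/p\in V\cap V'\cap A$, which is impossible. So $\bar g$ is non-constant, hence transcendental. It follows that $K[g]\cap A=O[g]$.

Complete $1,g$ to a basis $1,g,h$ of $V\cap A$, and write $h=\lambda h'+Q(g)$ as in (1). Comparing Jacobians gives $v_p(\lambda)=m-m'\ge0$. Hence $Q(g)\in A$, so $Q\in O[T]$. Therefore $A_V=O[g,\lambda h']$. ∎

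**Proposition 1.** *Let $V_0,\dots,V_l$ be a path in which $V_0$ is good, while $V_1$ and all $V_i$ with $0<i<l$ are bad. Choose a basis $1,f,g$ of $V_0\cap A$ with $g\in V_1$, and set $B=O[pf,g]$.*

*1) If $V_i$ is bad, then $V_i\cap A=V_i\cap B$. Its height for $B$ is one less than its height for $A$.*

*2) Suppose $V_l$ is good, and let $1,f',g'$ be a basis of $V_l\cap A$ with $g'\in V_{l-1}$. Then $B=O[pf',g']$. In particular, $V_0$ and $V_l$ are good for $B$, and $\kappa+\kappa\bar g=\kappa+\kappa\bar g'$.*

**Proof.** By Lemma 2, $A_{V_1}=O[g,p^mf]$ with $m\ge1$, so $A_{V_1}\subset B$.

Suppose that $A_{V_i}\subset B$, where $1\le i<l$. If the height of $V_{i+1}$ is at least that of $V_i$, Lemma 2 gives $A_{V_{i+1}}\subset A_{V_i}\subset B$.

Otherwise, Lemma 2 gives $A_{V_{i+1}}=C_0$ and $A_{V_i}=C_s$ for some $s\ge1$. Here
$$C_k=O[u,p^kw],$$
where $1,u,w$ is a basis of $V_{i+1}\cap A$ with $u\in V_i$, and $\bar u$ is transcendental. We claim:

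$(*)$ *If $k\ge1$ and $C_k\subsetneq B$, then $C_{k-1}\subset B$.*

Consider the maps
$$C_k/pC_k\longrightarrow B/pB\longrightarrow A/pA.$$
The first map is not injective. Otherwise $C_k\cap pB=pC_k$, and together with $B\subset C_k[1/p]$ this would give $B=C_k$. Its kernel is therefore a nonzero prime ideal.

The kernel of the composite is generated by the class of $p^kw$, because $\bar u$ is transcendental. This is a prime of height one containing the first kernel, so the two kernels coincide. Hence $p^kw\in pB$, which proves $(*)$.

Apply $(*)$ for $k=s,s-1,\dots$ Either we reach $C_0\subset B$, or we find $C_k=B$ for some $k\ge1$. In the second case, comparing Jacobians with respect to $A$ gives
$$k+v_p(j_A(V_{i+1}))=1.$$
So $k=1$ and $V_{i+1}$ is good.

If $V_{i+1}$ is bad, we must therefore be in the first case. By induction, $A_{V_i}\subset B\subset A$ for every bad $V_i$, and so $V_i\cap A=V_i\cap B$. The Jacobian of $B$ with respect to $A$ has valuation 1, which completes 1).

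If $V_l$ is good, take $i=l-1$, $u=g'$ and $w=f'$. Then $C_0=A\not\subset B$, so we are in the second case, and $B=C_1=O[g',pf']$. The image of $B$ in $A/pA$ is then both $\kappa[\bar g]$ and $\kappa[\bar g']$. Hence $\bar g'$ is an affine function of $\bar g$. ∎

We return to a PID $R$, with $r=p^nr'$ as in Theorem 2.

**Lemma 3.** *Let $V$ be a frame with $p\nmid j(V)$, joined to $E$ by a walk of frames with $j\mid r$. Let $B_1,\dots,B_s$ be $R_p$-models for which $V$ is good. Then $V$ can be joined to a good frame by a walk whose frames satisfy $j\mid r'$ and are good for every $B_i$.*

**Proof.** Let $1,f_0,g_0$ be a basis of $V\cap A$. We follow the given walk from $V$ to $E$ by elementary steps
$$(f_{i+1},g_{i+1})=(f_i+P_i(g_i),\,g_i)\quad\text{or}\quad(f_i,\,g_i+P_i(f_i)),\qquad P_i\in K[T].$$
This is possible: linear steps bring the second component into the next axis, and by (1) one more step crosses that axis. Every $\langle f_i,g_i\rangle$ belongs to the given walk, and the last one is $E$.

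By the Chinese remainder theorem, we can choose polynomials $P_i^*$ with $\deg P_i^*\le\deg P_i$ whose coefficients are:

- $q$-adically close to those of $P_i$, for every prime $q\mid r'$;
- $p$-adically close to $0$;
- integral at every other prime.

Starting from $(f_0,g_0)$ and using the $P_i^*$, we obtain pairs $(f_i^*,g_i^*)$. Their degrees are bounded independently of the approximations, and their frames form a walk. Take the approximations close enough for Remark 2) of Section 2 to apply.

At a prime $q\mid r'$, the frame $\langle f_i^*,g_i^*\rangle$ has the same height as $\langle f_i,g_i\rangle$. At $p$, it has the same height as $V$, for $A$ and for each $B_1,\dots,B_s$, and this height is zero. At a prime $\ell\nmid r$, we have $R_\ell[f_i^*,g_i^*]=R_\ell[f_0,g_0]=R_\ell[x,y]$.

All the new frames therefore have the required properties, and the last one has height zero at every prime. ∎

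**Proof (of Theorem 2).** 1) Affine and triangular automorphisms have depth 1, so ${\rm TA}_2(R)\subset\Gamma(1)$.

Conversely, let $V,V'$ be adjacent good frames. Complete a basis $1,g$ of $V\cap V'\cap A$ to bases $1,g,h$ of $V\cap A$ and $1,g,h'$ of $V'\cap A$. Then $R[g,h]=A=R[g,h']$, so the two pairs differ by a triangular automorphism over $R$. Two bases of the same $V\cap A$ differ by an affine automorphism. Following the path from $E$ to $\sigma E$ shows that every $\sigma\in\Gamma(1)$ is tame.

2) *The proposed generators belong to $\Gamma(r)$.* Since $\delta E=E$, the path of $T_p(\psi)$ is the image under $\delta$ of the path of $\psi$. For every frame $V$ we have $\delta(V\cap A)\subset\delta V\cap A$, whence $j(\delta V)\mid p\,j(V)$. Thus
$$\mathfrak d(T_p(\psi))\mid p\,\mathfrak d(\psi).\tag{2}$$

*They generate $\Gamma(r)$.* Let $\sigma\in\Gamma(r)$, with path $E=V_0,\dots,V_l=\sigma E$. Let
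$$0=i_0<i_1<\dots<i_s=l$$
be the indices of the frames of height zero at $p$. Whenever $i_{t+1}\ge i_t+2$, Proposition 1 attaches an $R_p$-model $B_t\subset R_p[x,y]$ to the segment from $V_{i_t}$ to $V_{i_{t+1}}$. Both ends of this segment are good for $B_t$.

For $0<t<s$, Lemma 3 joins $V_{i_t}$ to a good frame $W_t$. We choose this walk so that its frames are good for $B_{t-1}$ and $B_t$, whenever these are defined. We set $W_0=E$ and $W_s=\sigma E$. Let $\omega_t$ be the resulting walk
$$W_t\ \rightsquigarrow\ V_{i_t}\ \rightsquigarrow\ V_{i_{t+1}}\ \rightsquigarrow\ W_{t+1}.$$

Choose $\alpha_t\in{\rm GA}_2(R)$ with $\alpha_tE=W_t$, $\alpha_0={\rm id}$ and $\alpha_s=\sigma$. Then $\sigma$ is the product of the $\alpha_t^{-1}\alpha_{t+1}$. We study each factor separately. In doing so we may multiply $\alpha_t$ and $\alpha_{t+1}$ on the right by affine automorphisms, since these lie in $\Gamma(r')$.

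If $i_{t+1}=i_t+1$, all frames of $\omega_t$ satisfy $j\mid r'$. Hence $\alpha_t^{-1}\alpha_{t+1}\in\Gamma(r')$.

Otherwise, set $B=A\cap B_t$. This ring localizes to $B_t$ at $p$ and agrees with $A$ at all other primes. The frame $W_t$ is good for both $A$ and $B_t$. Comparing Jacobians therefore gives
$$(W_t\cap A)/(W_t\cap B)\simeq R/pR.$$
By the theory of elementary divisors, $W_t\cap A$ has a basis $1,f,g$ such that $1,pf,g$ is a basis of $W_t\cap B$. We obtain $f',g'$ from $W_{t+1}$ in the same way. Checking at each prime, we get
$$A=R[f,g]=R[f',g'],\qquad B=R[pf,g]=R[pf',g'].$$

Hence there is $\psi=(F,G)\in{\rm GA}_2(R)$ with
$$pf'=F(pf,g),\qquad g'=G(pf,g).$$
Reducing the first equality modulo $pA$ shows that $\psi$ is $p$-admissible. Taking $\alpha_t=(f,g)$ and $\alpha_{t+1}=(f',g')$, we find $\alpha_t^{-1}\alpha_{t+1}=T_p(\psi)$.

It remains to bound the depth of $\psi$. The isomorphism $(pf,g):A\to B$ sends $E$ to $W_t$ and $\psi E$ to $W_{t+1}$. So it suffices to show that $j_B\mid r/p$ along $\omega_t$.

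Away from $p$, the heights for $B$ and for $A$ agree. At $p$, the heights for $B$ vanish on the two attached walks. On the frames strictly between $V_{i_t}$ and $V_{i_{t+1}}$, they are at most $n-1$ by Proposition 1. Thus $\psi\in\Gamma(r/p)$.

The last assertion of the theorem follows by induction on the number of prime factors of the depth, counted with multiplicity. ∎

**Remark.** Finding admissible automorphisms requires solving no equations. Take any $\psi\in\Gamma(r/p)$, and multiply it by a diagonal automorphism to make its Jacobian 1. Over the field $R/pR$, its reduction is a product of automorphisms $(x+P(y),y)$ and $(x,y+P(x))$. Lifting the polynomials $P$ gives a tame $\tau$ with $\tau^{-1}\psi\equiv{\rm id}$ modulo $p$. This automorphism is $p$-admissible and lies in $\Gamma(r/p)$.

## 4 Classification

Two automorphisms with the same second component differ on the right by a triangular automorphism. They therefore have the same depth. So we may define the *depth of a coordinate* $F=\sigma(y)$ to be $\mathfrak d(\sigma)$.

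Consider expressions built from tame automorphisms by products and transfers. The *$p$-nesting* of such an expression is the largest number of symbols $T_p$ nested inside one another.

**Theorem 3.** *Let $F$ be a coordinate of $R[x,y]$, of depth $r$.*

*1) There is an expression $\sigma$ with $\sigma(y)=F$ whose $p$-nesting equals $v_p(r)$ for every prime $p$. No expression for $F$ has smaller $p$-nesting at any prime. In particular, $F$ is tame if and only if $r\in R^*$.*

*2) Every nonzero element of $R$ is the depth of some coordinate. Hence $\Gamma(r_1)\subset\Gamma(r_2)$ if and only if $r_1\mid r_2$.*

**Proof.** 1) Theorem 2 gives, by induction, an expression with $p$-nesting at most $v_p(r)$ for all $p$. Conversely, use (2) and the fact that the $\Gamma(r)$ are groups. They show that the valuation at $p$ of the depth never exceeds the $p$-nesting.

2) For $r\ne0$, set $\Delta=rx+y^2$ and
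$$N_r=(x',y')=(x-2y\Delta-r\Delta^2,\ y+r\Delta).$$
Then $\Delta=rx'+y'^2$, and $N_r\in{\rm GA}_2(R)$. Its path is
$$E,\qquad V=\langle\Delta,y\rangle=\langle\Delta,y'\rangle,\qquad N_rE.$$
The module $V\cap A$ has basis $1,\Delta,y$, so $j(V)=r$ and $\mathfrak d(N_r)=r$. ∎

**Example.** For $R=K[z]$, the automorphism $N_z$ is Nagata's. It equals $T_z(\psi)$, where $\psi$ is the tame automorphism that fixes $D=x+y^2$ and sends $y$ to $y+zD$. The automorphism $N_{z^n}$ has length 2 but requires $n$ nested transfers.

## 5 Degenerations

In this section $k$ is an algebraically closed field of any characteristic, and $\mathcal G={\rm GA}_2(k)$. The set $\mathcal G_{\le n}$ carries the Zariski topology of the space of pairs of polynomials of degree at most $n$. We write $\mathcal G_d$ for the set of automorphisms of polydegree $d=(d_1,\dots,d_m)$. Closures are taken in $\mathcal G$.

The set $\mathcal G_d$ is the image under multiplication of an irreducible variety of reduced words, so it is irreducible and constructible. Its dimension is $\sum d_i+6$ (see [12]). This count holds in any characteristic: each step of a path contributes one parameter for the axis and $d_i-1$ for the next frame, and a basis of the last frame contributes six. Both $\mathcal G_d$ and its closure are stable under multiplication by affine automorphisms on either side.

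We use the following standard valuative criterion (compare [15]).

**Lemma 4.** *An element of $\mathcal G$ belongs to $\overline{\mathcal G_e}$ if and only if it is the reduction of an element of ${\rm GA}_2(k[[t]])$ having polydegree $e$ over $k((t))$.*

**Proof.** An automorphism of polydegree $e$ over an extension field satisfies all the equations of $\overline{\mathcal G_e}$. If it is defined over $k[[t]]$, so does its reduction.

Conversely, a point of $\overline{\mathcal G_e}$ lies on a curve, possibly constant, whose general point is in $\mathcal G_e$. A formal branch of this curve gives an endomorphism over $k[[t]]$ that is generically an automorphism of polydegree $e$. Its Jacobian has nonzero reduction, so Lemma 1 applies. ∎

An *$m$-cut* of a sequence $e$ is a way of writing $e$ as a concatenation of $m$ non-empty sequences $e^1,\dots,e^m$.

**Theorem 4.** *Let $d=(d_1,\dots,d_m)$ and $e$ be polydegrees, with $m\ge1$.*

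*1) Let $\sigma=\sigma_1\cdots\sigma_m\in\mathcal G_d$, with $\sigma_i\in\mathcal G_{(d_i)}$. Then $\sigma\in\overline{\mathcal G_e}$ if and only if some $m$-cut of $e$ satisfies $\sigma_i\in\overline{\mathcal G_{e^i}}$ for all $i$.*

*2) We have $\mathcal G_d\subset\overline{\mathcal G_e}$ if and only if some $m$-cut of $e$ satisfies $\mathcal G_{(d_i)}\subset\overline{\mathcal G_{e^i}}$ for all $i$.*

**Proof.** 1) The variety $\prod\overline{\mathcal G_{e^i}}$ is irreducible, and the product of a general tuple has polydegree $e$. So every product lies in $\overline{\mathcal G_e}$. This proves that the condition is sufficient.

Conversely, let $\sigma\in\overline{\mathcal G_e}$ and $O=k[[t]]$. By Lemma 4, $\sigma$ is the reduction of some $\tilde\sigma\in{\rm GA}_2(O)$ of polydegree $e$.

Every good frame $V$ on the path of $\tilde\sigma$ reduces to a frame $\bar V$ of $k[x,y]$, namely the image of $V\cap O[x,y]$. The reductions of two successive good frames share an axis. This follows from Lemma 2 if the two frames are adjacent, and from Proposition 1 otherwise. The reductions therefore form a walk from $E$ to $\sigma E$.

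This walk visits the frames $U_i=\sigma_1\cdots\sigma_iE$ in order. So there are good frames $V^0,\dots,V^m$, in this order on the path of $\tilde\sigma$, with $\bar V^i=U_i$. We take $V^0$ and $V^m$ to be the two ends of the path. These frames define an $m$-cut of $e$.

Choose $\alpha_i\in{\rm GA}_2(O)$ with $\alpha_iE=V^i$. Then $\alpha_{i-1}^{-1}\alpha_i$ has polydegree $e^i$. Its reduction equals $\sigma_i$ up to affine factors on both sides. By Lemma 4, $\sigma_i\in\overline{\mathcal G_{e^i}}$.

2) Sufficiency follows from 1). For necessity, let $\Omega\subset\prod\mathcal G_{(d_i)}$ be the set of tuples whose product has degree $\prod d_i$, that is, polydegree $d$. It is open and non-empty, hence irreducible and dense. By 1), $\Omega$ is covered by the finitely many closed sets $\prod\overline{\mathcal G_{e^i}}$ indexed by the $m$-cuts. One of them contains $\Omega$, and therefore contains $\prod\mathcal G_{(d_i)}$. ∎

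**Remark.**

**1)** In any characteristic, the length can only drop under degeneration. If the length is preserved, then $d_i\le e_i$ for all $i$. Over $\mathbb C$, these are the theorems of Furter in [14] and [15].

**2)** Conjecture 3 of [18] predicts that $\mathcal G_d\subset\overline{\mathcal G_e}$ whenever $d$ is shorter than $e$ and has a smaller sum. This fails for $d=(4,2)$ and $e=(2,2,3)$. Indeed, $\mathcal G_{(4)}$ lies neither in $\overline{\mathcal G_{(2)}}$ nor in $\overline{\mathcal G_{(2,2)}}$, for reasons of dimension.

**Theorem 5.** *Let $n\ge2$. The irreducible components of $\mathcal G_{\le n}$ are the sets $\overline{\mathcal G_d}$, where $d=(d_1,\dots,d_m)$ runs through the non-empty polydegrees such that*
$$d_1\cdots d_m\ \le\ n\ <\ d_1\cdots d_m\Big(1+\frac1{\max_i d_i}\Big).\tag{3}$$
*Distinct polydegrees give distinct components. The number of components is $n^{\rho+o(1)}$, where $\rho=1.7286\ldots$ is the real solution greater than 1 of $\zeta(\rho)=2$.*

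**Proof.** The variety $\mathcal G_{\le n}$ is the union of the finitely many irreducible closed sets $\overline{\mathcal G_d}$ with $\prod d_i\le n$. Distinct strata are disjoint and constructible. So an inclusion $\mathcal G_d\subset\overline{\mathcal G_e}$ with $d\ne e$ forces $\sum d_i<\sum e_i$. In particular, the closures are pairwise distinct.

The affine group lies in $\overline{\mathcal G_{(2)}}$. If a non-empty $d$ violates the second inequality in (3), increase its largest entry by one. The new stratum still lies in $\mathcal G_{\le n}$, and its closure contains $\mathcal G_d$. So $\overline{\mathcal G_d}$ is not a component.

Now suppose that $d$ satisfies (3) and that $\mathcal G_d\subset\overline{\mathcal G_e}$ with $e\ne d$. Take a cut as in Theorem 4, and let $\Pi_i$ be the product of the entries of $e^i$. Since the degree cannot increase in a limit, $\Pi_i\ge d_i$ for all $i$.

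For some index $i_0$ we have $e^{i_0}\ne(d_{i_0})$. By dimension, the sum of the entries of $e^{i_0}$ exceeds $d_{i_0}$. These entries are at least 2, so $\Pi_{i_0}\ge d_{i_0}+1$. Hence
$$\prod_i\Pi_i\ \ge\ d_1\cdots d_m\Big(1+\frac1{d_{i_0}}\Big)\ >\ n.$$
Thus $\mathcal G_e$ does not meet $\mathcal G_{\le n}$, and $\overline{\mathcal G_d}$ is a component.

We now count the components. For $s>\rho$, the sum of $(\prod d_i)^{-s}$ over all polydegrees equals $1/(2-\zeta(s))$. So there are $O(n^s)$ components.

For the lower bound, fix $M\ge3$ and define $\rho_M$ by $\sum_{a=2}^Ma^{-\rho_M}=1$. Let $N(X)$ be the number of sequences, possibly empty, with entries in $\{2,\dots,M\}$ and product at most $X$. For $X\ge M$ we have
$$N(X)=1+\sum_{a=2}^MN(X/a).$$
By induction, $N(X)\ge(X/M)^{\rho_M}$ for all $X\ge1$.

Take such a sequence with product $P\le n/M$, and append the entry $\lfloor n/P\rfloor\ge M$. The result satisfies (3). So for $n\ge M$ there are at least $(n/M^2)^{\rho_M}$ components. Finally, $\rho_M\to\rho$ as $M\to\infty$. ∎

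**Example.** The components of $\mathcal G_{\le8}$ correspond to $(8)$, $(4,2)$, $(2,4)$ and $(2,2,2)$.

## 6 Noncommutative lifts

Let $A_1(R)=R\langle x,y\rangle/(xy-yx-1)$ be the first Weyl algebra. Over a field $K$ we have two classical results.

- Every $\sigma\in{\rm GA}_2(K)$ lifts to a unique automorphism $\hat\sigma$ of $K\langle x,y\rangle$ ([4], [19]).
- If $\sigma$ has Jacobian 1, then $\hat\sigma$ fixes $xy-yx$ and induces an automorphism $\sigma^W$ of $A_1(K)$. Every automorphism of $A_1(K)$ arises in this way from a unique $\sigma$ ([5] in characteristic zero, [20] in general).

Both results come from tameness. They nevertheless survive over rings where tameness fails.

**Theorem 6.** *Let $R$ be a Krull domain, for instance a normal Noetherian domain.*

*1) Abelianization is an isomorphism ${\rm Aut}_R\,R\langle x,y\rangle\to{\rm GA}_2(R)$.*

*2) The map $\sigma\mapsto\sigma^W$ is an isomorphism from the group of elements of ${\rm GA}_2(R)$ of Jacobian 1 onto ${\rm Aut}_R\,A_1(R)$.*

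**Proof.** Over the fraction field, both maps are bijective, so only the integrality of coefficients is in question. Since $R$ is an intersection of discrete valuation rings, we may assume that $R=O$ is one. Let $p$ be its uniformizer and $A=O[x,y]$.

1) Consider the $\sigma\in{\rm GA}_2(O)$ for which $\hat\sigma$ and $\hat\sigma^{-1}$ are integral. They form a subgroup containing the tame automorphisms.

Let $\psi=(F,G)$ be a $p$-admissible element of this subgroup, with lift $(\hat F,\hat G)$. The lift of $T_p(\psi)$ is
$$\big(p^{-1}\hat F(px,y),\ \hat G(px,y)\big).$$
It is integral, because $\hat F(px,y)\equiv\hat F(0,y)=F(0,y)\equiv0$ modulo $p$. The same applies to $\psi^{-1}$. By Theorem 2, our subgroup is all of ${\rm GA}_2(O)$.

2) By 1), if $\sigma\in{\rm GA}_2(O)$ has Jacobian 1, then $\sigma^W\in{\rm Aut}_O\,A_1(O)$.

For the converse, let $V=\sigma E$ be a frame and $F=\sigma(L)\in V$, with $L\in E$. The element $\hat F=\hat\sigma(L)$ does not depend on the choice of $\sigma$, since affine automorphisms lift to themselves. Let $F^W$ be its image in $A_1(K)$. We claim:

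$(**)$ *If $F\in V\cap A$, then $\hat F\in O\langle x,y\rangle$. If moreover $F\notin pA$, then $F^W\notin pA_1(O)$.*

We argue by induction on the height of $V$. By 1), the claim is invariant under elements of ${\rm GA}_2(O)$ of Jacobian 1. It holds for $E$, and hence for every good frame.

Let $V$ be bad. By the same invariance, we may assume that $E$ is the last good frame on the path from $E$ to $V$, and that the next frame contains $y$. Proposition 1 gives $F=F_1(px,y)$, where $F_1\in\delta^{-1}V\cap A$ and $\delta^{-1}V$ has smaller height. By induction, $\hat F=\hat F_1(px,y)$ is integral.

Modulo $p$, both $\hat F$ and $F$ equal $F_1(0,y)$, a polynomial in $y$ alone. Since $\kappa[y]$ embeds in $A_1(\kappa)$, the claim $(**)$ follows.

Now let $\sigma\in{\rm GA}_2(K)$ have Jacobian 1, and suppose that $\sigma^W$ is integral. Apply $(**)$ to the multiples of $\sigma(x)$ and $\sigma(y)$ by powers of $p$ that lie in $A\smallsetminus pA$. This shows that $\sigma(x),\sigma(y)\in A$. By Lemma 1, $\sigma\in{\rm GA}_2(O)$. ∎
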